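\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Quot}{\mathsf{Quot}}
\newcommand{\fix}{\mathsf{fix}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fS}{\mathfrak S}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dd}{\mathsf d}
\newcommand{\pp}{\mathsf p}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
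\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{The Hilb-vs-Quot conjecture for irreducible plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hilb-vs-Quot conjecture of Cherednik and of Kivinen and Trinh, with its parabolic refinement, for every irreducible plane curve singularity, and for the singularities $x^m=y^n$ with $m,n$ arbitrary. We show that the two sides satisfy the same recursion, each step of which removes one Newton pair. This also gives a formula for their common value. From the Schr\"oder case, i.e.\ the hook coefficients, we deduce the conjecture of Oblomkov, Rasmussen and Shende for all torus links.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{ORS}, Oblomkov, Rasmussen and Shende conjectured that the triply graded Khovanov--Rozansky homology of the link of a plane curve singularity is computed by the weight polynomials of its nested Hilbert schemes. We call this the \emph{ORS conjecture}. At the level of Euler characteristics it is a theorem of Maulik \cite{Mau}.

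For torus knots both sides are known. The Hilbert schemes were paved by affine spaces in \cite{ORS}, and Mellit \cite{Mel} expressed the homology by rational $q,t$-Schr\"oder polynomials. The difficulty is to match the two sums. Kivinen and Trinh \cite{KT} observed that the second one naturally counts submodules of the normalization, rather than ideals, and their \emph{Hilb-vs-Quot conjecture} states that the two counts differ by a change of variables. For irreducible germs this goes back to Cherednik \cite{Ch}.

In \cite{KT} the Quot version of the ORS conjecture is proved for $x^m=y^n$ when $m,n$ are coprime or one divides the other. For torus knots, the Hilb-vs-Quot conjecture and the original ORS conjecture were known, to our knowledge, only up to three strands \cite{ORS,KT}. For general germs, Kivinen and Tsai \cite{KTs} counted the points of the compactified Jacobian, which corresponds to the limit $t\to1$ below.

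In this work we prove the Hilb-vs-Quot conjecture for a class of germs which contains all the irreducible ones, with any number of Puiseux pairs, and all the germs $x^m=y^n$ (Theorem~\ref{thm:main}). In particular, the Hilbert schemes of an irreducible germ have polynomial point counts which depend only on its knot. We deduce the ORS conjecture for all torus links (Theorem~\ref{thm:ORS}).

Our argument resembles the proof of the Schr\"oder case of the generalized Delta conjecture by D'Adderio, Iraci and Vanden Wyngaerd \cite{DIV}, which builds on \cite{Hag}. There, enumerators with different statistics are refined until they are closed under a recursion, and each is matched with one plethystic family, built from $e_n[X(1-q^k)/(1-q)]$. Here the refinement is by flags, the plethystic family is built from the functions $h_\alpha[X\kappa]$ of Section~3, and one step of the recursion removes a Newton pair. A recursion on paths that removes one level at a time, as in \cite{DIV}, gives the last step towards link homology. Borrowed ideas are credited where they appear.

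Section~2 contains the definitions and the main statement. In Section~3 we construct, in two ways, the operators that govern the recursion. In Section~4 we prove the recursion for both counts, and with it the main theorem. Section~5 treats the Schr\"oder case, and Section~6 lists what remains open.

\section{Statement of the Hilb-vs-Quot conjecture}

A \emph{germ} is a reduced ring $R=\CC[[x,y]]/(f)$ with a distinguished coordinate $x\nmid f$. We denote by $\widetilde R$ its normalization and by $\beta$ its number of branches, and we set $\delta=\dim\widetilde R/R$ and $n=\dim R/xR$. We write $[S]$ for the virtual weight polynomial of a variety $S$, in the variable $L=[\mathbb A^1]$.

\begin{definition}
For $\nu=(\nu_1,\dots,\nu_r)\vdash n$, a \emph{$\nu$-chain} is a sequence of fractional ideals
\[ M_0\supset M_1\supset\dots\supset M_r=xM_0,\qquad \dim M_{i-1}/M_i=\nu_i. \]
Let $\Hilb^l_\nu$ (resp.\ $\Quot^l_\nu$) be the variety of $\nu$-chains in which $M_0$ is a submodule of colength $l$ of $R$ (resp.\ of $\widetilde R$). With $m_\nu$ the monomial symmetric functions, we set
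\[ \Hilb_R(t,L)=\sum_{l,\nu}t^l[\Hilb^l_\nu]\,m_\nu,\qquad \Quot_R(t,L)=\sum_{l,\nu}t^l[\Quot^l_\nu]\,m_\nu. \]
\end{definition}

The usual Hilbert and Quot schemes correspond to $\nu=(n)$. The following conjecture is stated in \cite{KT}.

\begin{conjecture}[Hilb-vs-Quot]\label{conj}
$\Hilb_R(t,L)=\Quot_R(t,tL)$.
\end{conjecture}

Given coprime $a,b\geq1$, choose integers with $a'b+b'a=1$ and put
\begin{equation}\label{eq:theta}
\theta=x^{a'}y^{b'},\quad g=x^ay^{-b},\qquad\text{so that}\qquad x=\theta^bg^{b'},\quad y=\theta^ag^{-a'}.
\end{equation}
Suppose that $(\ord y,\ord x)$ is a multiple of $(a,b)$ on every branch. Then $R[\theta,g^{\pm1}]\subseteq\widetilde R$ is a product of germs $R_c$, one for each value $c$ of $g$ at the origin of a branch. The coordinates of $R_c$ are $\theta$, which is the distinguished one, and $g-c$. These germs form the strict transform of $R$ under a toric blow-up.

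\begin{definition}
A germ is \emph{isoclinic} if $n=1$, or if the hypothesis above holds for some choice of $y,a,b$ and all the $R_c$ are isoclinic. In the two cases we set, respectively,
\[ \cW_R=p_1\qquad\text{and}\qquad \cW_R=\Phi_{a,b}\Big(\prod_c\cW_{R_c}\Big), \]
where $\Phi_{a,b}$ is the $\QQ(q,t)$-linear operator on symmetric functions given in Definition~\ref{def:Phi}.
\end{definition}

\begin{example}\label{ex}
(i) Irreducible germs are isoclinic. Indeed, if $n>1$ we can choose $y$ with $n\nmid\ord y$, and then $\ord\theta<n$. With these choices $\cW_R=\Phi_{a_1,b_1}\cdots\Phi_{a_s,b_s}p_1$, where the $(a_i,b_i)$ are the Newton pairs. For generic $x$ they depend only on the knot of $R$.

(ii) Let $f$ be $x^m-y^n$ plus terms of higher weight, where $x$ and $y$ have weights $n$ and $m$. Write $(m,n)=d(a,b)$ with $a,b$ coprime. Then $R$ is isoclinic and $\cW_R=\Phi_{a,b}(p_1^d)$.
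\end{example}

\begin{theorem}\label{thm:main}
For every isoclinic germ, $[\Hilb^l_\nu]$ and $[\Quot^l_\nu]$ are polynomials in $L$, and
\[ \Hilb_R\Big(t,\frac1{qt}\Big)=\frac{\cW_R}{q^{\delta}(1-t)^{\beta}}=\Quot_R\Big(t,\frac1q\Big). \]
In particular Conjecture~\ref{conj} holds for $R$.
\end{theorem}

\section{Symmetric functions}

\subsection{Notation}

We follow \cite{Mac}, and we write $\Lambda^{(d)}$ for the symmetric functions of degree $d$. Two cases are treated in parallel. In \emph{case} (H) we set $u=qt$, and in \emph{case} (Q) we set $u=q$. In both, $v=u^{1/2}$ and $[k]=(v^{-k}-v^k)/(v^{-1}-v)$. For $l\geq0$ let $\phi(l)=t^l$. For $l<0$ let $\phi(l)=q^{-l}$ in case (H), and $\phi(l)=0$ in case (Q). We extend $\phi$ multiplicatively to $\ZZ^m$, and we use the alphabet
\[ \kappa=\sum_{l\in\ZZ}\phi(l)=\frac{1-u}{(1-q)(1-t)},\qquad p_k[X\kappa]=\frac{1-u^k}{(1-q^k)(1-t^k)}\,p_k. \]

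On Laurent polynomials in $z_1,\dots,z_m$, let $\partial_i=(z_i-z_{i+1})^{-1}(1-s_i)$ and
\[ \sigma_i=v^{-1}\big(1+(z_{i+1}-uz_i)\partial_i\big)\qquad(1\le i<m). \]
These operators satisfy the braid relations, $\sigma_i-\sigma_i^{-1}=v^{-1}-v$ and $\sigma_iz_{i+1}\sigma_i=z_i$. Together with the $z_i^{\pm1}$ they generate the affine Hecke algebra $\cH_m$. For $w\in\fS_m$, $\sigma_w$ is the product along a reduced word. The element
\begin{equation}\label{eq:pi}
\pi=\pi_m=\sigma_1\cdots\sigma_{j-1}\,z_j\,\sigma_j^{-1}\cdots\sigma_{m-1}^{-1}
\end{equation}
does not depend on $j$. We have $\pi\sigma_i=\sigma_{i+1}\pi$ with indices modulo $m$, which defines $\sigma_0$. The subalgebra $\cH_{m_1}\otimes\cH_{m_2}$ of $\cH_{m_1+m_2}$ acts on the first $m_1$ and on the last $m_2$ variables.

Let $\epsilon_k$ be the symmetrizing idempotent of the algebra generated by $\sigma_1,\dots,\sigma_{k-1}$, so that $\sigma_i\epsilon_k=v^{-1}\epsilon_k$ for $i<k$. For either sign,
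\begin{equation}\label{eq:coset}
[k+1]\,\epsilon_{k+1}=\epsilon_k\sum_{j=1}^{k+1}v^{\pm(j-1)}\sigma_k^{\pm1}\cdots\sigma_j^{\pm1}.
\end{equation}

Write $\mathbf c\in\ZZ^m$ as $w\lambda$, with $\lambda$ weakly decreasing and $w$ of minimal length. The nonsymmetric Hall--Littlewood polynomials $\mathcal E_{\mathbf c}=v^{\ell(w)}\sigma_wz^\lambda$ form a basis of the Laurent polynomials over $\ZZ[u]$. We denote by $\eta_{\mathbf c}$ the diagonal entries of $\eta\in\cH_m$ in this basis.

Finally, $\CT$ is the constant term after expansion in powers of $q$ and $t$, and $\Sym$ is the average over the permutations of the variables. The \emph{shuffle product} of symmetric rational functions $A$ and $B$, in $m_1$ and $m_2$ variables, is
\[ A*B=\Sym\Big[A(z_1,\dots,z_{m_1})B(z_{m_1+1},\dots)\prod_{i\le m_1<j}\omega(z_i/z_j)\Big],\qquad \omega(z)=\frac{(1-z)(1-qtz)}{(1-qz)(1-tz)}. \]
It is associative, and it is the same in the two cases. We write $[A,B]=A*B-B*A$.

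\subsection{Two Cauchy identities}

Define, in cases (H) and (Q) respectively,
\[ \cK=\frac{(1-u)^m\prod_{i<j}(1-uz_i/z_j)(1-w_i/w_j)}{\prod_{i\le j}(1-tz_i/w_j)(1-qw_i/z_j)},\qquad
\cK=\frac{\prod_{i<j}(1-utz_i/w_j)(1-w_i/w_j)}{\prod_{i\le j}(1-tz_i/w_j)\prod_{i<j}(1-uw_i/w_j)}, \]
and let $\mathbf Kf=\CT_w\,\cK f(w)$. In case (Q) the next lemma is a form of the Cauchy identity of \cite{BHMPS}. The kernel of case (H) is a two-sided analogue, similar in shape to the Baxter kernels of \cite{BDKK}.

\begin{lemma}\label{lem:cauchy}
The operator $\mathbf K$ commutes with $\sigma_1,\dots,\sigma_{m-1}$, and $\mathbf K\mathcal E_{\mathbf c}=\phi(\mathbf c)\mathcal E_{\mathbf c}$.
\end{lemma}

\begin{proof}
Write $1,2$ for the indices $i,i+1$. The eigenspaces of $\sigma_i$ consist of the functions symmetric in $z_1,z_2$, and of their products with $z_2-uz_1$. Up to a factor symmetric both in $z_1,z_2$ and in $w_1,w_2$, the kernel equals $(w_1-w_2)\mathcal G$, where in the two cases
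\[ \mathcal G=(z_2-uz_1)(w_1-tz_2)(z_1-qw_2),\qquad \mathcal G=(w_1-uw_2)(w_1-tz_2)(w_2-utz_1). \]
Let $\partial$ be the divided difference in $w_1,w_2$, and let $\Sigma=(w_1+w_2)(z_1+z_2)$. In case (H),
\[ \partial\mathcal G=(z_2-uz_1)(z_1-uz_2),\qquad \partial\big((w_2-uw_1)\mathcal G\big)=(z_2-uz_1)\big((1+u)(qw_1w_2+tz_1z_2)-u\Sigma\big). \]
In case (Q),
\[ \partial\mathcal G=(1+u)(w_1w_2+ut^2z_1z_2)-ut\Sigma,\qquad \partial\big((w_2-uw_1)\mathcal G\big)=t(z_2-uz_1)(w_1-uw_2)(w_2-uw_1). \]
Since we may symmetrize in $w_1,w_2$ under $\CT_w$, the operator $\mathbf K$ preserves both eigenspaces. Hence it commutes with $\sigma_i$.

It remains to prove $\mathbf Kz^\lambda=\phi(\lambda)z^\lambda$ for $\lambda$ weakly decreasing. We use induction on $m$. If $\lambda_1\geq0$, then $\cK w^\lambda$ is $(1-tz_1/w_1)^{-1}$ times a power series in $w_1$. So taking the constant term in $w_1$ substitutes $w_1=tz_1$ in this series. This gives $(tz_1)^{\lambda_1}$ times the integrand for the remaining variables, as all other factors containing $z_1$ cancel. If $\lambda_1<0$, then $\lambda_m<0$. In case (H) the same argument applies with $w_m=z_m/q$. In case (Q) only negative powers of $w_m$ occur, and we get $0$.
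\end{proof}

For $\eta\in\cH_m$, acting on the variables $z$, we set
\[ \tau(\eta)=\Sym\big[(\eta\cK)|_{w=z}\big]. \]
We call a rational function $A$ \emph{regular} if there is a symmetric Laurent polynomial $\widetilde A$ with
\[ A=\widetilde A\prod_{i\neq j}\frac{1-z_i/z_j}{(1-qz_i/z_j)(1-tz_i/z_j)}. \]

\begin{lemma}\label{lem:tau}
The function $\tau(\eta)$ is regular, and for every symmetric Laurent polynomial $f$
\begin{equation}\label{eq:trace}
\CT\, f\tau(\eta)=\sum_{\mathbf c\in\ZZ^m}\phi(\mathbf c)\,(f\eta)_{\mathbf c}.
\end{equation}
Moreover $\tau(\sigma_i\eta)=\tau(\eta\sigma_i)$ for $1\le i<m$, and $\tau(\eta_1\otimes\eta_2)=\tau(\eta_1)*\tau(\eta_2)$.
\end{lemma}

\begin{proof}
Complete the denominator of $\cK$ to a product symmetric in $z$ and in $w$; it then commutes with $\eta$. The numerator of $\eta\cK$ is divisible by the Vandermonde in $w$, so its symmetrization on the diagonal is divisible by the square of the Vandermonde. This proves regularity.

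Rescale $\eta$ so that it is defined over $\QQ[u]$. Modulo any power of the ideal $(q,t)$, the operator $f\eta\mathbf K$ has finitely many nonzero entries in the monomial basis. The two sides of \eqref{eq:trace} are its traces in the bases $z^{\mathbf c}$ and $\mathcal E_{\mathbf c}$. These traces determine $\tau(\eta)$, so the next claim follows from Lemma~\ref{lem:cauchy}.

Finally, the product of the factors of $\cK$ with $i\le m_1<j$ commutes with $\eta_1\otimes\eta_2$, and in both cases it becomes $\prod\omega(z_i/z_j)$ at $w=z$.
\end{proof}

\subsection{The family $U_{m,n}$}

For coprime $a\geq1$ and $b\geq0$, put $H_k=\tau(\pi_{ka}^{kb}\,\epsilon_k)$ and $H_0=1$. We define $U_{ka,kb}$ by
\begin{equation}\label{eq:defU}
\log\sum_{k\geq0}H_k\xi^k=\sum_{k\geq1}v^{ka}(v^{-k}-v^k)\,U_{ka,kb}\frac{\xi^k}k,
\end{equation}
with the logarithm taken for the product $*$. We will show that this family is the same in the two cases. Two lemmas are needed.

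Consider a word $\eta$ in $\pi,\sigma_1^{\pm1},\dots,\sigma_{m-1}^{\pm1}$, and colour the positions $1,\dots,m$ red and blue. Reading from right to left, $\sigma_i^{\pm1}$ swaps the colours at $i$ and $i+1$, while $\pi$ moves every colour one step to the right, cyclically. The word $\eta_{\rm red}$ has a letter $\pi$ each time red moves from $m$ to $1$, and a letter $\sigma_j^{\pm1}$ each time some $\sigma_i^{\pm1}$ acts on the $j$-th and $(j+1)$-st red positions. We define $\eta_{\rm blue}$ in the same way.

\begin{lemma}\label{lem:sep}
Suppose that the final colouring equals the initial one. Suppose also that each letter swapping different colours has exponent $1$ if red moves right, and $-1$ if red moves left. Then $\tau(\eta)=\tau(\eta_{\rm red})*\tau(\eta_{\rm blue})$.
\end{lemma}

\begin{proof}
For a set $S$ of $m_1$ red positions, let $w_S$ be the shortest permutation sending $\{1,\dots,m_1\}$ to $S$, and let $\sigma_S=\sigma_{w_S}$. If $i$ and $i+1$ have the same colour, then $\sigma_i\sigma_S=\sigma_S\sigma_j$ with $j=w_S^{-1}(i)$. If they have different colours, then $\sigma_i^{\pm1}\sigma_S=\sigma_{s_iS}$ with the prescribed sign.

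Let $\bar\pi=s_1\cdots s_{m-1}$. Writing $w=w's_{m-1}\cdots s_j$ with $w'\in\fS_{m-1}$, we get from \eqref{eq:pi} that $\pi\sigma_w=\sigma_{\bar\pi w}z_j$, where $j=w^{-1}(m)$. So $\pi\sigma_S$ equals $\sigma_{\bar\pi S}(\pi\otimes1)$ if $m$ is red, and $\sigma_{\bar\pi S}(1\otimes\pi)$ if $m$ is blue.

Altogether $\eta\sigma_S=\sigma_S(\eta_{\rm red}\otimes\eta_{\rm blue})$, and Lemma~\ref{lem:tau} applies.
\end{proof}

The second lemma uses specializations to geometric progressions, as in \cite{Neg}. For a regular $A\neq0$ in $m$ variables, let $l(A)$ be the largest $l$ with
\[ \widetilde A(\xi,q\xi,\dots,q^{l-1}\xi,z_{l+1},\dots,z_m)\neq0. \]
If this specialization has top degree $e$ in $\xi$, we call $e/l-(m-l)$ the \emph{slope} of $A$. We say that $A$ is \emph{full} if it is homogeneous and $l(A)=m$. The slope is then $\deg A/m$.

\begin{lemma}\label{lem:comm}
Let $A\neq0$ be regular and let $B$ be full, with different slopes. Then $[A,B]\neq0$ and $l([A,B])\geq l(A)+l(B)$.
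\end{lemma}

\begin{proof}
Let $B$ have $r$ variables and degree $s$, and let $m,l,e$ refer to $A$. The polynomial $\widetilde{A*B}$ is the symmetrization of $\widetilde A\widetilde B\prod\zeta(z,z')$, where $z$ and $z'$ run over the variables of $A$ and of $B$, and
\[ \zeta(z,z')=\frac{(1-qtz/z')(1-qz'/z)(1-tz'/z)}{1-z'/z}. \]
Set $l+r$ variables equal to $\xi,q\xi,\dots,q^{l+r-1}\xi$. Since $\zeta(qz,z)=0$, the left factor of a product must receive an initial segment of this progression. Also, $A$ receives at most $l$ of its terms and $B$ at most $r$. So one term survives in $A*B$, and one in $B*A$.

The factors $\zeta$ with both arguments in the progression give the same nonzero constant in the two terms. Moreover $\zeta(z,z')$ and $\zeta(z',z)$ are both asymptotic to $-qtz'/z$ as $z'\to\infty$. So the ratio of the two terms tends to $q^{ls+lr(m-l)-re}$ as $\xi\to\infty$. This is not $1$, because the slopes differ.
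\end{proof}

The recursion below is a relation of the elliptic Hall algebra \cite{BS}. Its proof is an algebraic version of a skein computation of Morton \cite{Mor}; see also \cite{MS,GN}.

\begin{theorem}\label{thm:U}
We have $U_{1,n}=z_1^n/((1-q)(1-t))$, and for $r,k\geq1$ and $as-br=1$,
\begin{equation}\label{eq:recU}
U_{r+ka,\,s+kb}=[U_{r,s},U_{ka,kb}].
\end{equation}
The functions $U_{m,n}$ are the same in cases {\rm(H)} and {\rm(Q)}.
\end{theorem}

\begin{proof}
The initial value follows from $\tau(z_1^n)=\kappa z_1^n$. Let $(m,n)=(r,s)+k(a,b)$, so that $an-bm=1$. We claim that
\begin{equation}\label{eq:arith}
ln\not\equiv c\pmod m\qquad\text{for }0<l<a\text{ and }1-k\le c\le k.
\end{equation}
Otherwise $l\equiv ac$. As $|l-ac|<ak<m$, this gives $l=ac$, which is impossible.

Let $\eta$ lie in the algebra generated by $\sigma_1,\dots,\sigma_k$, and let $2\le i\le k$. Then $\tau(\pi^n\eta\sigma_i)=\tau(\pi^n\sigma_{i-n}\eta)$. For $0<l<a$, the index $i-ln$ avoids $0,\dots,k+1$ modulo $m$, by \eqref{eq:arith}. So $\sigma_{i-ln}$ is not $\sigma_0$ and commutes with $\eta$, and we can repeat the step. After $a$ steps,
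\begin{equation}\label{eq:twist}
\tau(\pi^n\eta\sigma_i)=\tau(\pi^n\sigma_{i-1}\eta).
\end{equation}

Now consider $\pi^n\epsilon_k\sigma_k^{\pm1}\cdots\sigma_1^{\pm1}$, and give one colour to the $ka$ positions $i+ln$ with $1\le i\le k$ and $1\le l\le a$. By \eqref{eq:arith} they are distinct, and those in $\{1,\dots,k+1\}$ are $2,\dots,k+1$, for $l=a$. The letters $\sigma_k^{\pm1}\cdots\sigma_1^{\pm1}$ move these to $1,\dots,k$, and then $\pi^n$ restores the colouring. Comparing sums of positions, this colour moves $(kan-k)/m=kb$ times from $m$ to $1$. We call it blue for the upper sign and red for the lower one. Lemma~\ref{lem:sep} gives
\[ \tau(\pi^n\epsilon_k\sigma_k\cdots\sigma_1)=\tau(\pi_r^s)*H_k,\qquad \tau(\pi^n\epsilon_k\sigma_k^{-1}\cdots\sigma_1^{-1})=H_k*\tau(\pi_r^s). \]

Put $P_j=\tau(\pi_{r+ja}^{s+jb})$ and $Q_{k,j}=[k+1]\,\tau(\pi_{r+(j+k)a}^{s+(j+k)b}\,\epsilon_{k+1})$, with $Q_{-1,j}=0$. Apply the above to $(r+ja,s+jb)$ and use \eqref{eq:coset}, removing the letters $\sigma_i^{\pm1}$ with $i\geq2$ by \eqref{eq:twist}. We obtain
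\[ P_j*H_k=Q_{k,j}-vQ_{k-1,j+1},\qquad H_k*P_j=Q_{k,j}-v^{-1}Q_{k-1,j+1}. \]
Let $H=\sum_kH_k\xi^k$, and let $\mathsf S$ be the shift $j\mapsto j+1$ on sequences. Eliminating $Q$,
\[ H^{-1}*P*H=\frac{1-v\xi\mathsf S}{1-v^{-1}\xi\mathsf S}\,P. \]
Conjugation by $H$ commutes with $\mathsf S$, so $[P_0,\log H]=\sum_k(v^{-k}-v^k)P_k\xi^k/k$. By \eqref{eq:defU} this is \eqref{eq:recU}.

Every coprime pair $(m,n)$ with $m\geq2$ is a sum $(r,s)+(a,b)$ with $a,r\geq1$ and $as-br=1$. By induction and Lemma~\ref{lem:comm}, for coprime pairs $U_{m,n}$ is full and independent of the case. For $k\geq2$, the difference between the two versions of $U_{ka,kb}$ is regular, and by \eqref{eq:recU} it commutes with $U_{r,s}$ and with $U_{r+a,s+b}$. These have different slopes, so the difference is $0$ by Lemma~\ref{lem:comm}.
\end{proof}

Let $(m,n)=d(a,b)$ and let $\alpha$ be a composition of $d$. Set $\epsilon_\alpha=(\epsilon_{\alpha_1}\otimes\epsilon_{\alpha_2}\otimes\cdots)^{\otimes a}\in\cH_m$. Then
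\begin{equation}\label{eq:Halpha}
\tau(\pi^n\epsilon_\alpha)=H_{\alpha_1}*H_{\alpha_2}*\cdots.
\end{equation}
Indeed, for $\alpha=(d)$, conjugation by $\pi^n$ permutes the $a$ copies of $\epsilon_d$ cyclically, so by Lemma~\ref{lem:tau} the presence of one copy lets us insert the others. In general, colour the positions by their residues modulo $d$ and apply Lemma~\ref{lem:sep}. No letter swaps different colours, so either colour may be called red. Hence the $H_k$ commute.

\begin{definition}\label{def:Phi}
Let $\Theta$ be the algebra homomorphism with $\Theta(p_k)=(1-q^k)(1-t^k)U_{ka,kb}$. We define $\Phi_{a,b}\colon\Lambda^{(d)}\to\Lambda^{(bd)}$ by
\[ \Phi_{a,b}F=\sum_{\nu\vdash bd}\CT\big[h_\nu(z_1^{-1},\dots,z_m^{-1})\,\Theta(F)\big]\,m_\nu. \]
\end{definition}

By Theorem~\ref{thm:U} this operator does not depend on the case. By \eqref{eq:defU} and \eqref{eq:Halpha}, in each case
\begin{equation}\label{eq:Theta}
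\tau(\pi^n\epsilon_\alpha)=v^{m-d}\,\Theta\big(h_\alpha[X\kappa]\big).
\end{equation}
For example, \eqref{eq:recU} gives $\langle\Phi_{2,3}p_1,h_3\rangle=q+t$.

\section{Chains of lattices}

Let $\FF$ be a field with $L$ elements and let $1/L<t<1$. We set $u=1/L$, which determines $q\in(0,1)$ in each case. Fix $(m,n)=d(a,b)$ with $a,b\geq1$ coprime, and put
\[ \delta_0=(mn-m-n+d)/2,\qquad V=\FF((y))^m,\qquad G=GL(V). \]
A \emph{lattice} is an $\FF[[y]]$-lattice in $V$. A \emph{flag} is a decreasing sequence of lattices $(M_i)_{i\in\ZZ}$ with $\dim M_{i-1}/M_i=1$ and $M_{i+m}=yM_i$. We fix a flag $E_\bullet$, and we give a lattice $M$ the weight
\[ \phi(M)=\phi\big(\dim E_0/(E_0\cap M)\big)\,\phi\big(-\dim M/(E_0\cap M)\big). \]
Let $C_\nu(M,M')$ be the number of decreasing chains of lattices from $M$ to $M'$ with quotients of dimensions $\nu_1,\nu_2,\dots$. For $x\in G$ we set
\[ Z_\nu(x)=\sum_M\phi(M)\,C_\nu(M,xM),\qquad Z(x)=\sum_{\nu\vdash n}Z_\nu(x)m_\nu. \]

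For a composition $\alpha$ of $d$, let $I_\alpha$ be the set of integers congruent modulo $d$ to a partial sum of $\alpha$. Let $P_\alpha\subset G$ be the stabilizer of $(E_i)_{i\in I_\alpha}$. The set
\[ \cX_\alpha=\{x\in G\mid xE_i=E_{i+n}\text{ for all }i\in I_\alpha\} \]
is a coset of $P_\alpha$ which normalizes $P_\alpha$. We write $\EE_\alpha$ for the average over it. For $\alpha=(d)$ we omit the index, and we let $P^+$ be the kernel of $P\to GL_d(\FF)^a$. Note that $\cX_\alpha\subseteq\cX$.

For $x\in\cX$ define $\theta$ and $g$ by \eqref{eq:theta}. We call a lattice $N$ \emph{saturated} if $\theta N\subset N$ and $gN=N$; for instance, $E_0$ is saturated. Let $\bar g_N$ be the action of $g$ on the $d$-dimensional space $N/\theta N$, and let $\fix_\mu(\bar g_N)$ be the number of flags of subspaces of type $\mu$ that it fixes. We set
\[ Y_\mu(x)=\sum_{N\text{ saturated}}\phi(N)\,\fix_\mu(\bar g_N),\qquad Y(x)=\sum_{\mu\vdash d}Y_\mu(x)m_\mu. \]

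Call $x$ \emph{reduced} if its characteristic polynomial is squarefree, which holds almost everywhere. Then $V$ is free of rank one over a product of local fields. Up to powers of their uniformizers, only finitely many lattices are stable under a given order $\FF[[y]][y^cx]$, and $\phi$ decays geometrically on their translates. So the sums above converge, and so do the sums $J$ of Section~\ref{sec:hilb}.

The following is our recursion.

\begin{theorem}\label{thm:rec}
In both cases, for all but finitely many $L$, and then for all but finitely many $t$, every reduced $x\in\cX$ satisfies
\[ Z(x)=u^{-\delta_0}\,\Phi_{a,b}\,Y(x). \]
\end{theorem}

We first prove it on average. We then show, separately in each case, that $Z(x)$ is a linear function of $Y(x)$.

\subsection{Averages}

We recall the standard dictionary; see \cite{HKP} and \cite[Chapter~V]{Mac}.

The algebra $\cH_m$ is the convolution algebra of $G$-invariant functions on pairs of flags, supported on finitely many orbits. It has a basis $T_w$ indexed by the bijections $w\colon\ZZ\to\ZZ$ with $w(i+m)=w(i)+m$. The function $T_w$ is the indicator of the pairs $(M_\bullet,M'_\bullet)$ for which there are vectors $f_j$, with $f_{j+m}=yf_j$, such that
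\[ M_i=\langle f_j\mid j>i\rangle,\qquad M'_i=\langle f_{w(j)}\mid j>i\rangle. \]
We have $\sigma_i=vT_{s_i}$, and $\pi$ corresponds to $i\mapsto i+1$.

The Laurent polynomials are the invariant functions of a flag $M'_\bullet$ and a lattice $M$, with $1$ the indicator of $M=M'_0$. Up to scalars, the $\mathcal E_{\mathbf c}$ are the indicators of the orbits, and $\phi(\mathbf c)=\phi(M)$ when $M'_\bullet=E_\bullet$. By Tamagawa's formula, $C_\nu$ acts on the variable $M$ as multiplication by $v^{-n(m-1)}h_\nu(z_1^{-1},\dots,z_m^{-1})$.

In the basis of orbits $\pi$ acts by a permutation, and the action of $\sigma_i$ depends only on the sign of $c_i-c_{i+1}$. So a diagonal entry $\eta_{\mathbf c}$ depends only on the differences $c_i-c_j$ truncated to a bounded interval. It follows that \eqref{eq:trace} converges for $0<q,t<1$ to a rational function. By \eqref{eq:Theta}, the entries of $\Phi_{a,b}$ are rational and have no poles there. They lie in $\QQ(q,t)$, since they are the same for $v^2=q$ and for $v^2=qt$.

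\begin{proposition}\label{prop:avg}
We have $\EE_\alpha Y=h_\alpha[X\kappa]$ and $\EE_\alpha Z=u^{-\delta_0}\,\Phi_{a,b}\,h_\alpha[X\kappa]$.
\end{proposition}

\begin{proof}
By \eqref{eq:theta}, $Y_\mu(x)$ is the sum of $\phi(N_0)$ over the partial flags $(N_j)_{j\in I_\mu}$ with $xN_j=N_{j+n}$. The $P_\alpha$-orbit $O$ of a partial flag is described by the matrix $(c_{ij})_{i\in I_\alpha,j\in I_\mu}$ of the dimensions of $\gr^E_i\gr^N_jV$. This matrix is invariant under the shift of both indices by $m$.

For $N_\bullet\in O$, the flag $xN_\bullet$ is uniformly distributed on the orbit $xO$, which has the same size as $O$. So $O$ contributes $\phi(N_0)$ to the average if $N_{\bullet+n}\in xO$, and $0$ otherwise. The condition says that the matrix is invariant under the shift by $n$, hence under the shift by $d$. Such a matrix is an array of nonnegative integers $c_{i+ld,j}$, for $0\le i,j<d$ and $l\in\ZZ$, with marginals $\alpha$ and $\mu$. Its weight is $\prod\phi(l)^{c_{i+ld,j}}$. These weights add up to the coefficient of $m_\mu$ in $h_\alpha[X\kappa]$.

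For the second formula, note that $(\pi^n\epsilon_\alpha\psi)(E_\bullet,M)=\EE_\alpha\,\psi(xE_\bullet,M)$. Let $O$ be an orbit of lattices under the stabilizer of $E_\bullet$, and let $M\in O$. The diagonal entry of $C_\nu\pi^n\epsilon_\alpha$ at $O$ is
\[ \sum_{M'\in O}\EE_\alpha\,C_\nu(M,xM')=\sum_{M'\in O}\EE_\alpha\,C_\nu(M',xM'), \]
because $\cX_\alpha$ is invariant under that stabilizer. Now apply \eqref{eq:trace} and \eqref{eq:Theta}, and note that $v^{-n(m-1)}v^{m-d}=u^{-\delta_0}$.
\end{proof}

We also need averages over the smaller sets $xP^+$. Recall that the $\fix_\mu$ span the same space as the unipotent characters of $GL_d(\FF)$.

\begin{lemma}\label{lem:unip}
Let $C$ be a $G$-invariant function on pairs of lattices, or of partial flags of a given type, and let $O$ be a $P$-orbit. Then the average of $\sum_{M\in O}C(M,xpM)$ over $p\in P^+$ is a linear combination of the $\fix_\mu(\bar g_{E_0})$, with coefficients independent of $x\in\cX$.
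\end{lemma}

\begin{proof}
Let $C_x$ be the endomorphism of $\CC O$ with matrix $C(M,xM')$. For $p\in P$ we have $C_{xp}=C_xp$ and $C_{px}=pC_x$. The average is therefore the trace of $C_x$ on $(\CC O)^{P^+}$. This is the permutation module of $GL_d(\FF)^a$ on a product of partial flag varieties, so its constituents are tensor products of unipotent representations.

Fix $x_0\in\cX$ with $x_0^a=y^b$. It permutes the $a$ factors cyclically, so only constituents of the form $\chi^{\otimes a}$ contribute to the trace. On such an isotypic component, $C_{x_0}$ is the cyclic permutation tensored with an endomorphism of the multiplicity space. For $x=x_0p$, the contribution is thus a constant times the value of $\chi$ at the product of the components of $p$ around the cycle. This product is conjugate to $\bar g_{E_0}$.
\end{proof}

\subsection{Recursion for $\Quot$}

Every lattice $M$ lies in a smallest saturated lattice $\overline M=\sum_{i\geq0,\,j\in\ZZ}\theta^ig^jM$. Since $E_0$ is saturated, in case (Q) we have
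\begin{equation}\label{eq:sat}
Z_\nu(x)=\sum_{N\subseteq E_0\text{ saturated}}t^{\dim E_0/N}A_\nu(N),\qquad A_\nu(N)=\sum_{\overline M=N}t^{\dim N/M}C_\nu(M,xM).
\end{equation}
The next proof adapts the transversality argument of \cite{GKM}.

\begin{lemma}\label{lem:smooth}
The series $A_\nu(N)$ depends only on the conjugacy class of $\bar g_N$.
\end{lemma}

\begin{proof}
Filter $V$ by the lattices $\theta^jN$. Let $\fA_e$ be the space of endomorphisms raising the degree by at least $e$. Then $\gr\fA$ is the algebra of $\FF[y^{\pm1}]$-linear endomorphisms of $\gr V$, and $x\in\fA_b$ has an invertible symbol $\bar x$. The pair $(\gr V,\bar x)$ is determined up to isomorphism by the class of $\bar g_N$. So it suffices to show that $A_\nu(N)$ does not change when $x$ varies in $x+\fA_{b+1}$.

By Nakayama's lemma, $\overline M=N$ if and only if $M\subseteq N$ and $\gr_0M$ generates $\gr_0V$ under $\bar g_N$. This condition depends only on $\bar x$ and on the orbit of $M$ under $1+\fA_1$. Fix a chain of lattices $M_0\supset\dots\supset M_r$ of type $\nu$ with $\overline{M_0}=N$, and let $\fL=\{B\mid BM_0\subseteq M_r\}$. The proportion of the chains in its orbit that are counted by $A_\nu(N)$ is the probability that $p^{-1}xp\in\fL$, for $p$ uniform in $1+\fA_1$. It is zero unless $\bar x\gr M_0\subseteq\gr M_r$, so we assume this inclusion. We claim that
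\begin{equation}\label{eq:surj}
[\bar x,\gr_e\fA]+\gr_{e+b}\fL=\gr_{e+b}\fA\qquad(e\geq1).
\end{equation}

Let $B\in\gr_{-e-b}\fA$ be orthogonal to the left side for the trace form. Then $B$ commutes with $\bar x$. Lifting a homogeneous basis of $\gr M_0$, we see that $\gr\fL$ contains all $\FF[y]$-linear maps $\gr M_0\to\gr M_r$. So $B\bar x$ is orthogonal to all endomorphisms of degree $e$ of $\gr M_0$. Hence its entries in this basis lie in $y\FF[y]$, and it preserves $\gr M_0$. As it has negative degree, it kills $\gr_0M_0$. This space generates $\gr V$ under $\bar x^{\pm1}$ and $y^{\pm1}$, so $B=0$. This proves \eqref{eq:surj}.

For $B\in\fA_e$ and $x'\in x+\fA_{b+1}$ we have $(1+B)^{-1}x'(1+B)\equiv x'+[x,B]$ modulo $\fA_{b+e+1}$. By \eqref{eq:surj} and induction on $e$, the element $p^{-1}xp$ is uniformly distributed in $x+\fA_{b+1}$ modulo $(\fL\cap\fA_{b+1})+\fA_{b+e+1}$. Since $\fL\supseteq\fA_j$ for large $j$, our probability depends only on $x+\fA_{b+1}$.
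\end{proof}

\begin{proposition}\label{prop:linQ}
In case {\rm(Q)}, $Z_\nu(x)$ is a linear combination of the $Y_\mu(x)$, with coefficients independent of the reduced element $x\in\cX$.
\end{proposition}

\begin{proof}
Write $A_\nu=\sum_lA_{\nu,l}t^l$, where the $A_{\nu,l}$ are class functions on $GL_d(\FF)$. The series converges, being bounded by values of $Z_\nu$. By \eqref{eq:sat} it suffices to show that each $A_{\nu,l}$ is a combination of the $\fix_\mu$.

We use induction on $l$. The coefficient of $t^l$ in $Z_\nu(x)$ is then $A_{\nu,l}(\bar g_{E_0})$ plus a fixed combination of coefficients of the series $Y_\mu(x)$. Average this identity over $xP^+$, on which $\bar g_{E_0}$ is constant. The coefficients of $Z_\nu$ and $Y_\mu$ are sums over finitely many $P$-orbits, so Lemma~\ref{lem:unip} gives the claim.
\end{proof}

\subsection{Recursion for $\Hilb$}\label{sec:hilb}

In this subsection we are in case (H). For a reduced $x\in\cX$ and $\eta\in\cH_m$, set
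\[ J(\eta)=\sum_{M_\bullet}\phi(M_0)\,\eta(M_\bullet,xM_\bullet). \]
This functional is not a trace. We show that it still admits a reduction in the spirit of He and Nie \cite{HN}.

\begin{lemma}\label{lem:rel}
Let $m\geq2$ and $S=1+T_{s_0}$. Then
\begin{align}
J(T_{s_i}\eta)&=J(\eta T_{s_i})\qquad(1\le i<m),\label{eq:R1}\\
J(S\eta S)&=Lt\,J(\pi\eta S\pi^{-1})+t^{-1}J(\pi^{-1}\eta S\pi).\label{eq:R2}
\end{align}
\end{lemma}

\begin{proof}
The first relation holds because $T_{s_i}$ does not move $M_0$. Let $\rho$ be a uniformly random $\FF$-linear functional on $V/E_0$. Since $qt=1/L$,
\begin{equation}\label{eq:rho}
\phi(M)=t^{[E_0:M]}\Pr\big(\rho(M)=0\big),
\end{equation}
where $[E_0:M]\in\ZZ$ is the relative codimension. Given $M_{-1}\supset M_1$, there are $L+1$ choices of $M_0$. The functional $\rho$ kills all of them if it kills $M_{-1}$, exactly one if it kills $M_1$ but not $M_{-1}$, and none otherwise. Hence
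\[ \sum_{M_0}\phi(M_0)=Lt\,\phi(M_{-1})+t^{-1}\phi(M_1). \]
By $G$-invariance, $J(S\eta S)$ is $J(\eta S)$ with the weight $\phi(M_0)$ replaced by this sum. Replacing it by $\phi(M_{\mp1})$ gives $J(\pi^{\pm1}\eta S\pi^{\mp1})$.
\end{proof}

Write $w(i)=\bar w(i)+mc_i$ for $1\le i\le m$, with $\bar w\in\fS_m$. We regard $c_i$ as the \emph{label} of the edge $i\to\bar w(i)$. Let $\Omega$ be the finite set of those $w$ whose labels are nonnegative with sum $n$. It is a union of double cosets of $\fS_m$.

On a cycle of $\bar w$ with average label $\bar c$, define a function $D$, up to an additive constant, by $D(\bar w(i))-D(i)=c_i-\bar c$. The \emph{gap} of the cycle is $\max D-\min D$. We call the cycle \emph{balanced} if its gap is less than $1$, and $w$ balanced if all its cycles are.

We first solve the relations at $L=t=1$. Then $\cH_m$ is a group algebra, in which $z_i$ adds $m$ to the integers congruent to $i$. Let $\dd_iw=z_i^{-1}wz_i$; this operation lowers $D(i)$ by $1$. We have $\pi=z_1\bar\pi=\bar\pi z_m$ and $s_0=\dd_m(1\;m)$. So \eqref{eq:R1} says that $J$ is invariant under conjugation by $\fS_m$. Given this, \eqref{eq:R2} for $\eta=\dd_mw$ is the case $(i,j)=(1,m)$ of
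\begin{equation}\label{eq:R3}
J\Big((1-\dd_i)(1-\dd_j)\big(w+w\cdot(i\;j)\big)\Big)=0\qquad(i\neq j),
\end{equation}
and the other cases are conjugate to it.

\begin{lemma}\label{lem:one}
Let $J\colon\Omega\to\QQ$ be invariant under conjugation by $\fS_m$, and satisfy \eqref{eq:R3} whenever the eight terms lie in $\Omega$. If $J$ vanishes on the balanced elements, then $J=0$.
\end{lemma}

\begin{proof}
We use downward induction on the number of cycles, and then induction on the number of unbalanced cycles. Fix an unbalanced cycle of $w\in\Omega$. It has labels on both sides of $\bar c$, so every integer within distance $1$ of $\bar c$ is nonnegative.

Let $D$ be maximal at $i$ and minimal at $j$, and consider \eqref{eq:R3} for $\dd_j^{-1}w$. The labels in its eight terms are those of $w$, except that the edges entering $i$ or leaving $j$ may lose $1$, and the edges leaving $i$ or entering $j$ may gain $1$. The edges of the first kind have labels at least $\bar c$. An edge $j\to i$ may lose $2$, but its label is at least $\bar c+1$. So all the terms lie in $\Omega$. The four terms containing $(i\;j)$ have more cycles, so
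\begin{equation}\label{eq:R4}
J(w)-J(\dd_iw)-J(\dd_j^{-1}w)+J(\dd_i\dd_j^{-1}w)=0.
\end{equation}
If the gap exceeds $1$, the last three terms have a smaller gap, or the same gap and fewer extremal vertices. By a further induction we may assume that the gap is $1$.

In this case, each extremal vertex may be put at the minimum or at the maximum. This gives elements $w_{\mathbf e}$, indexed by binary vectors $\mathbf e$. They lie in $\Omega$, since their labels on this cycle are within distance $1$ of $\bar c$. By \eqref{eq:R4}, all mixed second differences of $\mathbf e\mapsto J(w_{\mathbf e})$ vanish, so this function is affine.

Modulo $1$, the function $D$ changes by $-\bar c$ at each step. So the extremal vertices are equally spaced, and the pattern of $D$ between two consecutive ones is always the same. Hence rotating $\mathbf e$ conjugates $w_{\mathbf e}$, and $J(w_{\mathbf e})$ is an affine function of the sum of the entries of $\mathbf e$. It vanishes at the two constant vectors, for which the cycle is balanced. So it vanishes identically.
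\end{proof}

\begin{proposition}\label{prop:linH}
In case {\rm(H)}, for all but finitely many $L$, and then for all but finitely many $t$, $Z_\nu(x)$ is a linear combination of the $Y_\mu(x)$, with coefficients independent of the reduced element $x\in\cX$.
\end{proposition}

\begin{proof}
Up to a constant factor, $Z_\nu(x)$ is the value of $J$ at $(M_\bullet,M'_\bullet)\mapsto C_\nu(M_0,M'_0)$. This element lies in the span $\cH_\Omega$ of the $T_w$ with $w\in\Omega$.

Each relation used in Lemma~\ref{lem:one} is the specialization at $L=t=1$ of an instance of \eqref{eq:R1} or \eqref{eq:R2} supported in $\Omega$, with coefficients in $\ZZ[L,t^{\pm1}]$. Choose one balanced element in each $\fS_m$-conjugacy class of balanced elements. By Lemma~\ref{lem:one}, these elements and the relations span $\cH_\Omega$ at $L=t=1$. So they span it wherever a certain nonzero minor in $\ZZ[L,t^{\pm1}]$ does not vanish. It remains to treat $J(T_w)$ for one $w$ in each balanced class.

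On each cycle let $o=-D$, with the constant chosen so that $\min o$ is a small positive number depending only on $\bar c$. We take these numbers to have irrational differences for different $\bar c$. Then $o$ has values in $[0,1)$, and after conjugating $w$ we may assume that it is weakly increasing. Extend it by $o(i+m)=o(i)+1$. Then $o(w(i))=o(i)+\bar c(i)$, where the average $\bar c(i)$ of the cycle of $i$ is determined by $o(i)$.

Suppose that $T_w(M_\bullet,xM_\bullet)=1$, and set $\deg f=o(i)$ for $f\in M_{i-1}\setminus M_i$. Let $c$ be the smallest of the averages. If $\bar c(i)=c$, the description of $T_w$ gives $\deg xf=\deg f+c$, and by iteration $\deg x^lf=\deg f+lc$ for all $l\geq0$. Since $x^ay^{-b}$ stabilizes a lattice, this forces $c=b/a$. But $b/a$ is the average of all the labels. So $J(T_w)=0$, unless all the cycles have average $b/a$.

In the remaining case, the fibres of $o$ are the blocks $\{ld+1,\dots,ld+d\}$, and $w$ shifts them by $n$. So $T_w(M_\bullet,xM_\bullet)=1$ implies $xM_{ld}=M_{ld+n}$. Thus $N=M_0$ is saturated and $M_{ld}=\theta^lN$. Move $(\theta^lN)_l$ to $(E_{ld})_l$ by an element of $G$. The flags refining the latter form a $P$-orbit on which $P^+$ acts trivially. By Lemma~\ref{lem:unip}, the number of our flags with $M_0=N$ is a fixed combination of the $\fix_\mu(\bar g_N)$. Hence $J(T_w)$ is a fixed combination of the $Y_\mu(x)$.
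\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
By Propositions~\ref{prop:linQ} and~\ref{prop:linH}, some linear map sends $Y(x)$ to $Z(x)$ for all reduced $x\in\cX$. Average over $\cX_\alpha$. By Proposition~\ref{prop:avg}, this map agrees with $u^{-\delta_0}\Phi_{a,b}$ on the $h_\alpha[X\kappa]$, which span $\Lambda^{(d)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

First let $R$ be an isoclinic germ over $\FF$ whose branches are defined over $\FF$. Let $Z_R$ be the sum of $\phi(M_0)m_\nu$ over all $\nu$-chains, where $\phi$ refers to $E_0=\widetilde R$. We claim that, with $L$ and $t$ as in Theorem~\ref{thm:rec},
\begin{equation}\label{eq:ZR}
Z_R=u^{-\delta}\kappa^\beta\,\cW_R.
\end{equation}
For $n=1$ we have $Z_R=\kappa p_1$. Otherwise let $V$ be the total ring of fractions, and choose $E_\bullet$ with $E_{ld}=\theta^l\widetilde R$. Multiplication by $x$ is a reduced element of $\cX$, and $Z(x)=Z_R$. The saturated lattices are the fractional ideals of $\prod_cR_c$, so $Y(x)=\prod_cZ_{R_c}$.

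The toric blow-up is a sequence of point blow-ups with multiplicities $de_i$, where the $e_i$ come from Euclid's algorithm and satisfy $\sum e_i^2=ab$ and $\sum e_i=a+b-1$. By Noether's formula it lowers $\delta$ by $\sum\binom{de_i}2=\delta_0$. So \eqref{eq:ZR} follows from Theorem~\ref{thm:rec} by induction.

Let us now read $\Hilb_R$ and $\Quot_R$ as generating functions of point counts. In case (Q) we have $Z_R=\Quot_R$ and $\kappa=1/(1-t)$, which gives the second equality of the theorem.

In case (H) we use \eqref{eq:rho}; the resulting formula is essentially due to St\"ohr \cite{Sto}. The functionals $\rho$ are the residue pairings with the regular differentials $\psi$ on $\widetilde R$, and almost surely $\psi$ is nonzero on each branch. The dualizing module of $R$ is $R\psi_0$, where $\psi_0$ has poles of total order $2\delta$. So $\rho$ kills a fractional ideal $M$ if and only if $M\subseteq(\psi_0/\psi)R$. The latter is a free module, of relative codimension $-\delta-\ord\psi$ in $\widetilde R$. Therefore
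\[ Z_R=\EE\big(t^{-\delta-\ord\psi}\big)\,\Hilb_R=t^{-\delta}\Big(\frac{1-u}{1-q}\Big)^{\beta}\Hilb_R, \]
and \eqref{eq:ZR} gives the first equality.

Both equalities hold for all but finitely many $t$ in an interval, hence as identities of power series. So each point count is a rational function of $L$. It is an integer for infinitely many $L$, so it is a polynomial.

Finally let $R$ be a complex germ. Truncating the parametrizations of the branches at a high order changes neither $R\subseteq\widetilde R$ nor the ideal $xR$. So all the data are defined over a finitely generated subring of $\CC$. After inverting finitely many elements, all the reductions to finite fields are isoclinic with the same pairs $(a,b)$, and the exceptional values of $L$ do not occur. By Katz's theorem \cite{Katz}, if all the reductions of a variety have $F(L)$ points for one polynomial $F$, then its weight polynomial is $F(L)$. This completes the proof.\qed

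\section{The Schr\"oder case}

Let $\Hilb^{l,j}$ be the variety of pairs of ideals $(x,y)I\subseteq I'\subseteq I$ with $\dim R/I=l$ and $\dim I/I'=j$. The ORS conjecture states that
\[ \mathsf{ORS}_R(\mathsf a,t,L)=\sum_{l,j}t^l\mathsf a^jL^{\binom j2}[\Hilb^{l,j}] \]
is, up to a normalizing monomial, the Poincar\'e series of the Khovanov--Rozansky homology of the link of $R$. Our $t$, $L$ and $\mathsf a$ are the monomials $q^2$, $t^2$ and $a^2t$ of \cite{ORS}.

Hogancamp and Mellit \cite{HM} proved that the Poincar\'e series of the torus link $T(m,n)$ is $\pp(0^n,0^m)$. Here $\pp(\emptyset,\emptyset)=1$ and, for binary words $\vv,\ww$ with $l$ ones each,
\begin{gather*}
\pp(\vv1,\ww1)=(q^l+\mathsf a)\,\pp(\vv,\ww),\qquad \pp(\vv0,\ww1)=\pp(\vv,1\ww),\qquad \pp(\vv1,\ww0)=\pp(1\vv,\ww),\\
\pp(\vv0,\ww0)=q^{-l}\pp(1\vv,1\ww)+tq^{-l}\pp(0\vv,0\ww).
\end{gather*}
We have exchanged their $q$ and $t$. The product $qt$ records twice the homological degree, and it corresponds to $1/L$.

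\begin{theorem}\label{thm:ORS}
For all $m,n\geq1$, the ORS conjecture holds for the germs of Example~\ref{ex}{\rm(ii)}, i.e.
\[ \mathsf{ORS}_R\Big(\mathsf a,t,\frac1{qt}\Big)=\pp(0^n,0^m). \]
\end{theorem}

\begin{proof}
For a symmetric function $F$, let $F^\circ$ be $F[1-z]$ at $z=-\mathsf a$. It depends only on the hook coefficients of $F$. If $F$ enumerates the flags fixed by a nilpotent operator with $e$ Jordan blocks, then $F$ is a modified Hall--Littlewood polynomial, and by \cite[Chapter~III]{Mac}
\[ F^\circ=\prod_{i<e}(1+\mathsf aL^i)=\sum_j\mathsf a^jL^{\binom j2}\genfrac[]{0pt}{}ej_L. \]
For $y$ acting on $I/xI$ we have $e=\dim I/(x,y)I$. So $\mathsf{ORS}_R=\Hilb_R^\circ$ for point counts, and then also for weight polynomials, by Katz's theorem. By Theorem~\ref{thm:main} and Proposition~\ref{prop:avg}, it suffices to prove that $\EE_{(1^d)}Z^\circ=\pp(0^n,0^m)$ in case (Q), where $L=1/q$.

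Give order $i$ to the vectors of $E_i\setminus E_{i+1}$. The orbits of lattices $M\subseteq E_0$ under $P_{(1^d)}$ are indexed by their sets of orders $\Delta$. These are the cofinite subsets of $\NN$ with $\Delta+m\subseteq\Delta$. The lattice $xM$ is uniformly distributed in the orbit of $\Delta+n$, which has the same size. So, fixing $M$, the orbit of $\Delta$ contributes
\[ t^{|\NN\setminus\Delta|}\sum_{M'}\ \prod_{i<\dim M/(M'+yM)}(1+\mathsf aL^i), \]
where $M'$ runs over the sublattices of $M$ with orders $\Delta+n$. In particular we need $\Delta+n\subseteq\Delta$.

Let $\Gamma=\Delta\setminus(\Delta+m)$ and $\lambda(j)=|\Gamma\cap[j-n,j)|$. The echelon basis of $M'$ has one vector of order $\gamma+n$ for each $\gamma\in\Gamma$. This vector has a free coefficient for each element of $\Delta\setminus(\Delta+n)$ larger than $\gamma+n$, and there are $|(\gamma,\gamma+n]\setminus\Delta|$ of them. So the number of lattices $M'$ is $\prod_{j\notin\Delta}L^{\lambda(j)}$.

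A uniformly random $M'$ is spanned by independent uniform vectors of $M$ of these orders. Divide the part of $M/yM$ of order at least $j$ by those vectors with $\gamma+n\geq j$. Let $e_j$ be the dimension of the quotient, and let $\Psi_j(\mathsf a)$ be the expectation of $\prod_{i<e_j}(1+\mathsf aL^i)$.
\begin{itemize}
\item If $\lambda(j+1)=\lambda(j)$, then $e_j=e_{j+1}$.
\item If $\lambda(j+1)=\lambda(j)+1$, we call $j$ a \emph{rise}. Then $e_j=e_{j+1}+1$, so $\Psi_j(\mathsf a)=(1+\mathsf a)\Psi_{j+1}(\mathsf aL)$.
\item If $\lambda(j+1)=\lambda(j)-1$, we call $j$ a \emph{fall}. Then we divide by one more uniform vector, which is zero with probability $L^{-e_{j+1}}$. This gives $\Psi_j(\mathsf a)=\Psi_{j+1}(\mathsf a/L)$.
\end{itemize}
Hence $\Psi_0$ is the product of $1+\mathsf aL^{\lambda(j)}$ over the rises. Matching each rise from a given height with a fall back to it, we get
\[ \EE_{(1^d)}Z^\circ=\sum_\Delta\ \prod_{j\in\NN\setminus\Delta}tq^{-\lambda(j)}\prod_{j\text{ rise}}q^{-\lambda(j)}\prod_{j\text{ fall}}\big(q^{\lambda(j+1)}+\mathsf a\big). \]

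We now build $\Delta$ one level $j=0,1,2,\dots$ at a time, with the encoding of \cite{GMV}. Let $\vv$ record whether $i\in\Delta$, for those $i=j-1,\dots,j-n$ with $i-m\notin\Delta$. Define $\ww$ in the same way, with $m$ and $n$ exchanged. Then $\vv$ has $\lambda(j)$ ones, and the pair starts at $(0^n,0^m)$ and ends at $(\emptyset,\emptyset)$.

If $j-m-n\in\Delta$, the pair does not change at level $j$, and there is no factor. Otherwise its last letters record whether $j-n$ and $j-m$ lie in $\Delta$. If both do, then $j$ is a fall. If exactly one does, then $j\in\Delta$ and there is no factor. If neither does, then either $j$ is a rise or $j\notin\Delta$. In each case, the new pair and the factor are those of the recursion for $\pp$. So the sum is the expansion of $\pp(0^n,0^m)$ in powers of $t$.
\end{proof}

\section{Open problems}

Our proof does not cover Conjecture~\ref{conj} for reducible germs which are not isoclinic. For them, a Newton polygon with several edges appears at some step. The proof of Lemma~\ref{lem:smooth} then fails, because $x$ no longer shifts the filtration by a single degree. It is natural to expect that $\Theta(F)$ should be replaced by a shuffle product with one factor for each edge.

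For an irreducible germ with several Puiseux pairs, Theorem~\ref{thm:main} computes the geometric side of the ORS conjecture. The answer has the iterated form predicted in \cite{CP,KTs}. What remains is a statement about knots alone: that the Khovanov--Rozansky homology of the corresponding iterated cable has Poincar\'e series $(\Phi_{a_1,b_1}\cdots\Phi_{a_s,b_s}p_1)^\circ/(1-t)$, up to a monomial.

Finally, our results concern weight polynomials. It would be interesting to lift them to homology, for instance to the module structure conjectured by Kivinen \cite{Kiv} for the Hilbert schemes of $x^n=y^{dn}$.

\end{document}
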